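\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[T1]{fontenc}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand\N{\mathbb N}
\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\R{\mathbb R}
\newcommand\kk{\Bbbk}
\newcommand\p{\mathfrak p}
\newcommand\cO{\mathcal O}
\newcommand\ep{\varepsilon}
\DeclareMathOperator\supp{supp}
\DeclareMathOperator\red{red}
\DeclareMathOperator\conv{conv}

\title[Membership in quadratic modules]{The membership problem for quadratic
modules and finite convergence of sums of squares hierarchies}
\author{Claude}
\date{Autonomous unpublished manuscript}

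\begin{document}

\begin{abstract}
The theorems of Putinar and Schm\"udgen provide sums of squares certificates for
\emph{strictly} positive polynomials on compact semialgebraic sets. For polynomials
with zeros, such certificates may or may not exist. We prove that the existence of a
Putinar certificate is \emph{undecidable}, already for linear polynomials and one
fixed archimedean description of a box. So is finite convergence of Lasserre's
hierarchy. For Schm\"udgen certificates, in contrast, both questions are
\emph{decidable} in any number of variables. The algorithm rests on a facial reduction
over noetherian rings and on a local-global principle for systems of quadratic forms
over function fields.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{quadratic module} generated by polynomials $g_1,\dots,g_s\in\R[x]$ in the
variables $x=(x_1,\dots,x_n)$ is the set $M(g)$ of all polynomials
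\[
\sigma_0+\sigma_1g_1+\dots+\sigma_sg_s
\]
in which the $\sigma_i$ are sums of squares. If products of the $g_i$ are admitted as
further generators, one obtains the \emph{preordering} $T(g)$. The elements of both sets
are visibly nonnegative on $S(g):=\{g_1\ge0,\dots,g_s\ge0\}\subseteq\R^n$. The subject of
this article is the \emph{membership problem}: Is there an algorithm which, given $f$ and
$g$, decides whether $f\in M(g)$, or whether $f\in T(g)$?

The question matters in polynomial optimization. Lasserre's hierarchy \cite{las} bounds
the minimum $f_*$ of $f$ on $S(g)$ from below by searching for representations of
$f-\lambda$ of increasing degree. By the theorems of Putinar \cite{pu} and Schm\"udgen
\cite{sm}, the bounds tend to $f_*$ if $M(g)$ is archimedean, or if $S(g)$ is compact and
one works with $T(g)$. Whether they \emph{reach} $f_*$ is a membership problem for
$f-f_*$, a polynomial with zeros.

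Many sufficient conditions for membership are known. They come from local-global
principles \cite{sc,ma} and from pure states \cite{bss}, and they imply that finite
convergence is the generic behavior \cite{nie}. Much less is known about deciding a given
instance. Degree bounds for Putinar certificates, such as \cite{zg}, depend on a margin of
positivity, while the bounds in \cite{lpr} concern certificates with denominators.
Augustin \cite{au} solved the membership problem in one variable, and Wagner \cite{wa}
proved that one can decide whether $M(g)$ is archimedean. On the negative side, Laurent and
Vargas \cite{lv} and Vargas \cite{va} showed that deciding finite convergence is NP-hard.
Undecidability is known for related questions with unboundedly many variables, see for
example \cite{ds}. To our knowledge, the decidability of membership and of finite
convergence in $\R[x]$ has remained open, for quadratic modules as well as for preorderings.

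\smallskip
We settle these questions, and the answer separates the two Positivstellens\"atze. There is
a fixed tuple $g$ over $\Q$ such that $S(g)$ is a box, $M(g)$ is archimedean, and both
membership in $M(g)$ and finite convergence are undecidable for \emph{linear} $f$.
Membership in preorderings is undecidable too, but only in the noncompact case. If $S(g)$ is
compact, then membership in $T(g)$ and finite convergence of the corresponding hierarchy are
decidable, with no assumption on the dimension, the singularities, or the zeros of $f$. We
do not bound the running time.

The method comes from the exact duality theory of Klep and Schweighofer \cite{ks} for
semidefinite programming. They repair the failure of duality on a spectrahedron by
collecting the linear polynomials $\ell$ for which $-\ell^2$ has a certificate, cutting the
problem down accordingly, and repeating. This is a sums of squares form of facial reduction
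\cite{bw}. Nilpotent errors are then absorbed by a truncated binomial series. We run the same
process with \emph{no bound on the degrees}. The faces become modules, and a naive reduction
need not stop. The binomial series shows that it does stop if each step is taken at a
suitable prime ideal. A single step is then a problem over a function field, which we solve by
induction on the dimension. For the negative result we use facial reduction in the opposite
direction: we design $g$ so that one step leaves a prescribed linear system in unknown sums of
squares, and we show that such systems encode Diophantine equations.

\subsection*{Reader's guide}
Section \ref{sec:not} lists the conventions and the classical theorems that we use. Section
\ref{sec:red} develops the facial reduction. Its two main ingredients are the termination
result, Theorem \ref{thm:red}, and the local-global principle, Theorem \ref{thm:lgp}. Section
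\ref{sec:mem} turns to the membership problem. Decidability is proved in Corollaries
\ref{cor:dec} and \ref{cor:decfc}, and undecidability in Corollaries \ref{cor:undec} and
\ref{cor:undecT}. The undecidability proofs do not depend on Section \ref{sec:red}. We finish
with three examples.

\section{Notation and terminology}\label{sec:not}

Let $\N=\{1,2,\dots\}$ and $\N_0=\N\cup\{0\}$, and let $\kk$ be the field of real algebraic
numbers. Rings are commutative and contain $\Q$. The transpose of a matrix $P$ is $P^*$, and
$\Sigma A^2$ is the set of sums of squares in a ring $A$.

\subsection{Quadratic modules and hierarchies}

Put $g_0:=1$. The module $M=M(g)$ is \emph{archimedean} if $N-\|x\|^2\in M$ for some
$N\in\N$. Its \emph{support} is the ideal $\supp M:=M\cap-M$. Note that $T(g)$ is itself a
finitely generated quadratic module.

\begin{theorem}[Putinar \cite{pu}, Schm\"udgen \cite{sm}]\label{thm:ps}
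If $M(g)$ is archimedean, it contains every polynomial that is strictly positive on $S(g)$.
If $S(g)$ is compact, then $T(g)$ is archimedean.
\end{theorem}

Let $M^{(d)}$ consist of the sums $\sum_i\sigma_ig_i$ with $\sigma_i\in\Sigma\R[x]^2$ of
degree at most $2d$. Suppose that $S(g)$ is compact and nonempty, and let $f_*$ be the minimum
of $f$ on it. The hierarchy of $M$ has \emph{finite convergence} for $f$ if
\[
\sup\{\lambda\in\R\mid f-\lambda\in M^{(d)}\}=f_*\qquad\text{for some }d.
\]
For $M(g)$ this is Lasserre's hierarchy, and for $T(g)$ we speak of the Schm\"udgen hierarchy.

\subsection{Function fields and valuations}

A \emph{function field} is a finitely generated field extension $K$ of $\kk$. A valuation of
$K$ is \emph{divisorial} if its ring is a discrete valuation ring and a localization of a
finitely generated $\kk$-algebra. A structure is \emph{existentially closed} in an extension if
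every existential sentence with parameters from the smaller structure which holds in the larger
one holds in the smaller one. Besides Tarski's transfer principle and resolution of
singularities \cite{hi}, we need three results.

\begin{theorem}[Pfister, see {\cite[Chapter XI]{lam}}]\label{thm:pf}
In a field of transcendence degree at most $n$ over $\kk$, every sum of squares is a sum of
$2^n$ squares.
\end{theorem}

\begin{theorem}[Ax--Kochen--Ershov, see \cite{kp,ku}]\label{thm:ake}
Let $H\subseteq F$ be valued fields, with $H$ henselian of residue characteristic $0$. If the
residue field and the ordered value group of $H$ are existentially closed in those of $F$, then
$H$ is existentially closed in $F$.
\end{theorem}

\begin{theorem}[Greenberg \cite{gr}]\label{thm:gr}
Let $\cO\supseteq\Q$ be a henselian discrete valuation ring with uniformizer $t$. For every
finite system of polynomial equations over $\cO$ there is $j\in\N$ such that each solution
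modulo $t^j$ is congruent modulo $t$ to a solution in $\cO$.
\end{theorem}

\subsection{Algorithms}

The input of an algorithm has coefficients in $\kk$. By Tarski's principle, applied in each
degree, a polynomial over $\kk$ that lies in $M(g)$ for such $g$ has a representation over
$\kk$. Finitely generated $\kk$-algebras and modules over them are given by generators and
relations. We freely use that kernels and radicals can be computed, and that inclusions of
submodules and primality of ideals can be tested \cite{se}.

\section{Facial reduction for sums of squares}\label{sec:red}

This section shows how to compute all vectors that can take part in a given system of sums of
squares identities. Subsection \ref{subs:prime} reduces the task from rings to their residue
fields. Subsections \ref{subs:ord}--\ref{subs:cert} reduce it from a function field to rings of
smaller dimension. The two reductions are combined in Subsection \ref{subs:alg}.

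\subsection{Null families}

Let $U,V$ be finitely generated modules over a noetherian ring $A$. A \emph{quadratic map}
$q\colon U\to V$ is given by $q(u)=\beta(u,u)$ with $\beta$ symmetric and bilinear. For a
submodule $W\subseteq U$, let $V_W$ be the submodule generated by $q(W)$, or equivalently by
$\beta(W,W)$.

\begin{definition}
Let $C(q)$ be the set of finite sums of values of $q$, and put
\[
Z(q):=\{u\in U\mid -q(u)\in C(q)\}.
\]
A \emph{null family} is a finite family $u_1,\dots,u_m\in U$ with $\sum_jq(u_j)=0$. Thus $Z(q)$
consists of the members of all null families. We call $q$ \emph{full} if $Z(q)=U$.
\end{definition}

The condition $-q(u)\in C(q)$ is our substitute for the certificate $-f^2=\operatorname{tr}(AS)$
of \cite[Proposition 3.3.1]{ks}.

\begin{lemma}\label{lem:basic}
\begin{enumerate}[\rm(a)]
\item $Z(q)$ is a submodule of $U$, and it is generated by a single null family.
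\item $C(q)\cap-C(q)=V_{Z(q)}$.
\item The formation of $Z(q)$ commutes with localization.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), use $q(au)=a^2q(u)$ and $-q(u+w)=q(u-w)-2q(u)-2q(w)$. Then concatenate null families
containing finitely many generators.

The set $C(q)\cap-C(q)$ is a submodule because every element of $A$ is a difference of two
squares, and it contains $q(Z(q))$. Conversely, if $\sum_jq(u_j)\in-C(q)$, then all $u_j$ lie in
$Z(q)$. This gives (b).

For (c), multiply a null family over the localization by a suitable element of the
multiplicative set.
\end{proof}

\begin{lemma}\label{lem:short}
Let $H$ be a real field of transcendence degree at most $n$ over $\kk$. For every finite family
$(u_j)$ in $H^r$ there is a family $(u_j')$ of $r2^n$ vectors with
$\sum_ju_j'u_j'^*=\sum_ju_ju_j^*$. The two families have the same span, and
$\sum_jq(u'_j)=\sum_jq(u_j)$ for every quadratic map $q$.
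\end{lemma}

\begin{proof}
Put $G:=\sum_ju_ju_j^*$ and choose an invertible $P$ with $PGP^*$ diagonal. The diagonal entries
are sums of squares, so Theorem \ref{thm:pf} gives the $u_j'$. The sum $\sum_jq(u_j)$ is a linear
function of $G$. Since $H$ is real, the span of the $u_j$ is the column space of $G$.
\end{proof}

\subsection{Reduction at a prime ideal}\label{subs:prime}

Let $W\subseteq U$ be a submodule and $\p$ a prime ideal of $A$ with residue field $\kappa$. Then
$\beta$ induces a quadratic map of finite-dimensional vector spaces
\[
q_{W,\p}\colon W\otimes_A\kappa\longrightarrow V_W\otimes_A\kappa.
\]
It is essential that the target is formed with $V_W$ and not with $V$. We define
\[
\red_\p(W):=\{w\in W\mid w\otimes1\in Z(q_{W,\p})\}.
\]
Null families in $W$ are mapped to null families. Hence
\begin{equation}\label{eq:sound}
Z(q)\subseteq W\quad\implies\quad Z(q)\subseteq\red_\p(W).
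\end{equation}

\begin{theorem}[Finite facial reduction]\label{thm:red}
There are prime ideals $\p_1,\dots,\p_N$ of $A$, not necessarily distinct, such that
\[
Z(q)=\red_{\p_N}(\cdots\red_{\p_1}(U)\cdots).
\]
\end{theorem}

\begin{proof}
Write $Z:=Z(q)$ and let $Z\subsetneq W\subseteq U$. Choose $\p$ minimal among the primes with
$(W/Z)_\p\ne0$. Then $(W/Z)_\p$ has finite length.

\smallskip
{\bf Claim.} The map $q_{W,\p}$ is not full.

\smallskip
By Lemma \ref{lem:basic}(c) we may assume that $A$ is local with maximal ideal $\p$. Choose
$e\in\N$ with $\p^eW\subseteq Z$. If $q_{W,\p}$ were full, Nakayama's lemma would give generators
$w_1,\dots,w_m$ of $W$ with $\sum_iq(w_i)\in\p V_W$. Since the $\beta(w_i,w_j)$ generate $V_W$,
there is then a symmetric matrix $E$ with entries in $\p$ such that
\[
\sum_{i,j}(I+E)_{ij}\,\beta(w_i,w_j)=0.
\]
As in the proof of \cite[Corollary 4.2.4]{ks}, we take the truncated square root
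\[
P:=\sum_{i=0}^{2e-1}\binom{1/2}{i}E^i.
\]
This matrix is symmetric and invertible, and $P^2\equiv I+E$ modulo $\p^{2e}$. So the elements
$w_i':=\sum_jP_{ij}w_j$ generate $W$, and
\[
\sum_iq(w_i')=\sum_{i,j}(P^2)_{ij}\,\beta(w_i,w_j)\in\p^{2e}V_W\subseteq V_Z\subseteq-C(q)
\]
by Lemma \ref{lem:basic}(b). Thus all $w_i'$ lie in $Z$, which contradicts $W\ne Z$. The claim
follows.

\smallskip
By the claim, replacing $W$ with $\red_\p(W)$ lowers the length of $(W/Z)_\p$. After finitely many
steps at $\p$ this module is zero, and the closed set of primes at which $W/Z$ is nonzero has
become strictly smaller. Starting from $W=U$, we reach $W=Z$ because the spectrum of $A$ is a
noetherian space.
\end{proof}

\subsection{Ordered vector spaces}\label{subs:ord}

Over $\R$, a quadratic map that is not full is detected by a linear functional. Over other fields
we use an ordered vector space instead. The next two proofs extend arguments from Prestel's theory
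of semiorderings \cite{pr} to vector spaces.

\begin{lemma}\label{lem:ord}
Let $K$ be a field and let $q\colon K^r\to V$ be a quadratic map whose values span $V$. Suppose
that $q$ is not full. Then $K$ is real, and there are a surjective linear map
$\lambda\colon V\to V'\neq0$ and a total order on the additive group $V'$ such that:
\begin{enumerate}[\rm(i)]
\item $\lambda(q(u))\ge0$ for all $u\in K^r$;
\item if $e\ge0$ and $a\in K$, then $a^2e\ge0$;
\item if $e>0$ and $e'\in V'$, then $e'\le\sigma e$ for some $\sigma\in\Sigma K^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $-1\in\Sigma K^2$, every quadratic map is full. So $K$ is real. Call a nonempty subset of $V$ a
cone if it is closed under addition and under multiplication by squares. For a cone $P$, the set
$P\cap-P$ is a subspace. Hence $P=V$ as soon as $P$ contains a basis and its negative. Since
$C(q)\neq V$, Zorn's lemma gives a cone $P\supseteq C(q)$ which is maximal with $P\ne V$.

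If $e\notin P$, then $P+(\Sigma K^2)e=V$. In particular $-(1+\sigma)e\in P$ for some
$\sigma\in\Sigma K^2$. As $(1+\sigma)^{-1}\in\Sigma K^2$, we get $-e\in P$. So $P$ defines a total
order on $V':=V/(P\cap-P)$, and (i) and (ii) hold. If the class of $e$ is positive, then
$-e\notin P$ and therefore $P-(\Sigma K^2)e=V$. This is (iii).
\end{proof}

\begin{proposition}\label{prop:abs}
Let $K$ be a function field and suppose that $q\colon K^r\to V$ is not full. Then $q$ is not full
over the completion $\widehat K$ for some absolute value of $K$. This absolute value comes either
from an embedding $K\subseteq\R$ or from a valuation of rank one which is trivial on $\kk$.
\end{proposition}

\begin{proof}
We may assume that the values of $q$ span $V$. Apply Lemma \ref{lem:ord} and choose a basis
$e_1,\dots,e_l>0$ of $V'$. Then $S:=\{a\in K\mid ae_1\ge0\}$ is a semiordering of $K$. Put
\[
\cO:=\{a\in K\mid N-a^2\in S\text{ for some }N\in\N\}.
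\]
The identities $(a+b)^2+(a-b)^2=2a^2+2b^2$ and $N^2-a^2b^2=N(N-b^2)+b^2(N-a^2)$ show that $\cO$ is
a ring containing $\Q$. If $a\notin\cO$, then $a^2-1\in S$ and so $1-a^{-2}\in S$. Thus $\cO$ is a
valuation ring, and $1-a^2\in S$ for all $a$ in its maximal ideal.

If $\cO\ne K$, then $\cO$ contains $\kk$ and has finite rank, and we take the absolute value of its
coarsening of rank one. If $\cO=K$, then $S$ is an archimedean semiordering. It is therefore an
ordering \cite[\S1]{pr} and embeds $K$ into $\R$. In both cases
\begin{equation}\label{eq:small}
|a|<1\quad\implies\quad 1-a^2\in S.
\end{equation}

Fix $i$ and choose nonzero $\sigma,\tau\in\Sigma K^2$ with $e_i\le\sigma e_1$ and $e_1\le\tau e_i$.
Write $\sigma\tau=c_1^2+\dots+c_N^2$. Applying \eqref{eq:small} to the elements $Nc_\nu a$ and
summing, we get $1-\sigma\tau a^2\in S$ whenever $|a|$ is small. For such $a$,
\[
\tau a^2e_i\le\sigma\tau a^2e_1\le e_1\le\tau e_i.
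\]
Hence $(1-a^2)e_i\ge0$ and $2(1+a)e_i=(1+a)^2e_i+(1-a^2)e_i\ge0$.

Consequently all elements of $V'$ near $e:=e_1+\dots+e_l$ are positive. If $q$ were full over
$\widehat K$, Lemma \ref{lem:basic}(b) would give $-e=\sum_j\lambda(q(u_j))$ with
$u_j\in\widehat K^r$. Approximating the $u_j$ in $K^r$, we would find nonnegative elements
arbitrarily near $-e$. This is impossible.
\end{proof}

\subsection{A local-global principle}

The absolute values in Proposition \ref{prop:abs} need not have a finite description. We now
replace them by divisorial valuations. For a single quadratic form, results of this kind go back to
Br\"ocker \cite{br} and Prestel \cite{pr}; see \cite{su} for the role of prime divisors. The idea of
approximating a valuation by simpler ones is taken from Kuhlmann and Prestel \cite{kp}.

\begin{lemma}\label{lem:ec}
Let $\Gamma\subseteq\Gamma'$ be ordered abelian groups. Then $\Gamma$ is existentially closed in
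$\Gamma'$ in each of the following cases:
\begin{enumerate}[\rm(a)]
\item $\Gamma$ is a dense subgroup of $\R$ and $\Gamma'/\Gamma$ is torsion-free;
\item $\Gamma=\Z$ and $1$ is the least positive element of $\Gamma'$.
\end{enumerate}
\end{lemma}

\begin{proof}
This is well known. Consider a finite system of linear equations and strict inequalities, with
integer coefficients and constants in $\Gamma$, which is solvable in $\Gamma'$.

In case (a), put the equations into Smith normal form. They then fix some of the unknowns, whose
values must lie in $\Gamma$, and leave the others free. The remaining strict inequalities are
solvable in $\R$ by Fourier--Motzkin elimination, and so in $\Gamma$ by density.

In case (b), a solution generates together with $\Z$ a lexicographic product $\Delta\times\Z$. This
embeds into $(\Delta\otimes\Q)\times\Z$, which is an elementary extension of $\Z$ by Presburger's
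theorem.
\end{proof}

\begin{theorem}[Local-global principle]\label{thm:lgp}
Let $K$ be a function field of transcendence degree $n\ge1$. A quadratic map $q\colon K^r\to K^l$
is full if and only if it is full over the henselization of $K$ at every divisorial valuation.
\end{theorem}

\begin{proof}
A spanning null family remains one over any extension field, so the condition is necessary. Assume
now that it holds. Let $\Phi$ be the existential sentence, with parameters in $K$, saying that $q$
has a spanning null family of $r(2^n+1)$ vectors.

The sentence $\Phi$ holds in each of the henselizations. For a real one, this is Lemma
\ref{lem:short}. For a nonreal one, write $-1=\sum_{\nu=1}^{2^n}c_\nu^2$ by Theorem \ref{thm:pf},
and take the standard basis vectors together with their multiples by the $c_\nu$.

Let $R$ be the local ring of a nongeneric point on a smooth model of $K$. Let $t_1,\dots,t_c$ be a
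regular system of parameters, and let $\kappa$ be a field containing the residue field of $R$. Power
series expansion gives an embedding
\begin{equation}\label{eq:laurent}
K\hookrightarrow\kappa((t_c))\cdots((t_1)).
\end{equation}
The field on the right is henselian for the $t_1$-adic valuation, which restricts to the divisorial
valuation of $K$ with ring $R_{(t_1)}$. Therefore \emph{$\Phi$ holds in every field of the form}
\eqref{eq:laurent}.

By Proposition \ref{prop:abs}, it suffices to prove $\Phi$ in the completions that occur there.

\smallskip
{\bf Case 1.} The completion comes from an embedding $K\subseteq\R$.

\noindent
Let $X$ be a smooth affine model of $K$ on which the coefficients of $q$ are regular. The embedding
is a point $\xi\in X(\R)$ lying on no proper subvariety over $\kk$. Let $Y\subseteq X(\R)$ be the set
of points at which the specialization of $\Phi$ fails in $\R$. It is semialgebraic over $\kk$. If
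$\xi\in Y$, then $\xi$ is an interior point of $Y$, so the interior of $Y$ contains a point
$\eta\in X(\kk)$. Form \eqref{eq:laurent} at $\eta$ with $\kappa=\kk$, and order this field so that
the $t_i$ are infinitesimal. In its real closure, the generic point of $X$ is infinitesimally close
to $\eta$. By Tarski's principle $\Phi$ fails there, a contradiction. Hence $\xi\notin Y$.

\smallskip
{\bf Case 2.} The completion comes from a valuation $v$ of rank one.

\noindent
Let $\kappa$ be its residue field and $\Gamma\subseteq\R$ its value group. We may assume that
$\Gamma$ is dense or equal to $\Z$. Enumerate $K^\times=\{a_1,a_2,\dots\}$, with $v(a_1)=1$ if
$\Gamma=\Z$.

For each $j$, resolution of singularities provides a smooth projective model on which
$a_1,\dots,a_j$ are morphisms to $\mathbb P^1$, and on which their zeros and poles together form a
simple normal crossings divisor. Let $R_j$ be the local ring at the center of $v$. Its residue field
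is a subfield of $\kappa$. It has regular parameters $t_1,\dots,t_c$, with $c\ge1$ depending on $j$,
such that for each $i\le j$
\begin{equation}\label{eq:mono}
a_i\text{ or }a_i^{-1}\text{ is a unit of $R_j$ times }t_1^{\alpha_1}\cdots t_c^{\alpha_c},
\qquad\alpha\in\N_0^c.
\end{equation}
If $\Gamma=\Z$, then $a_1$ is a unit times a single parameter, because all $v(t_\nu)$ are positive.
We number the parameters so that this one is $t_c$.

Let $F_j$ be the field \eqref{eq:laurent} formed with $R_j$ and $\kappa$. It carries a henselian
valuation $v_j$ with residue field $\kappa$ and lexicographically ordered value group $\Z^c$, whose
least positive element is $v_j(t_c)$. Let $(F,v')$ be a nonprincipal ultraproduct of the $(F_j,v_j)$,
with value group $\Gamma'$. It is henselian, it contains $K$, and it satisfies $\Phi$.

Let $a\in K^\times$. By \eqref{eq:mono}, for all large $j$ the values $v(a)$ and $v_j(a)$ have the
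same sign, and if they are zero then $a$ has the same residue for $v$ and $v_j$. So $v'$ extends $v$,
and the residue field extension is the diagonal embedding of $\kappa$ into an ultrapower. This
embedding is elementary. If $v'(a)\in N\Gamma'$ with $N\in\N$, then for some large $j$ the exponents
in \eqref{eq:mono} are divisible by $N$, and so $v(a)\in N\Gamma$. Thus $\Gamma'/\Gamma$ is
torsion-free. If $\Gamma=\Z$, then $v'(a_1)$ is the least positive element of $\Gamma'$.

By Lemma \ref{lem:ec} and Theorem \ref{thm:ake}, the henselization of $(K,v)$ is existentially closed
in $F$. So $\Phi$ holds in the henselization, and hence in the completion.
\end{proof}

\subsection{Certificates over function fields}\label{subs:cert}

Fullness is certified by a spanning null family. We can now certify its failure as well.

\begin{definition}\label{def:obs}
Let $q\colon K^r\to K^l$ be a quadratic map over a function field. An \emph{obstruction} for $q$
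consists of
\begin{enumerate}[\rm(1)]
\item a finite extension $L$ of $K$, a finitely generated $\kk$-algebra $B$ with fraction field $L$, a
nonzero nonunit $t\in B$, and $j\in\N$;
\item a quadratic map $q'\colon B^{r'}\to B^{l'}$ with $r'\ge1$, a surjective linear map
$\pi\colon L^r\to L^{r'}$, and a linear map $\lambda\colon L^l\to L^{l'}$,
\end{enumerate}
such that $\lambda\circ q=q'\circ\pi$ over $L$ and
\begin{equation}\label{eq:obs}
Z(q'\bmod t^j)\subseteq t\,(B/t^jB)^{r'}.
\end{equation}
\end{definition}

\begin{proposition}\label{prop:obs}
Let $K$ be a function field of transcendence degree $n\ge1$. Then $q$ has an obstruction if and only
if it is not full. For every obstruction,
\[
Z(q)\subseteq K^r\cap\ker\pi\subsetneq K^r.
\]
\end{proposition}

\begin{proof}
Let an obstruction be given. Since $\bigcap_it^iB=0$, a nonzero null family of $q'$ over $L$ could be
scaled to have entries in $B$, not all divisible by $t$. This is excluded by \eqref{eq:obs}. Hence
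$\pi$ vanishes on $Z(q)$. It does not vanish on $K^r$, since $K^r$ spans $L^r$.

Conversely, suppose that $q$ is not full. By Theorem \ref{thm:lgp}, it is not full over the
henselization $H$ at some divisorial valuation. Let $\cO$ be the valuation ring of $H$ and $t\in K$ a
uniformizer. Apply Lemma \ref{lem:ord} over $H$ and extend $\lambda$ linearly to $H^l$. The field $H$
is real, and by Hensel's lemma so is its residue field.

Suppose $\lambda(q(w))=0$. Then
\[
0\le\lambda(q(u+aw))=\lambda(q(u))+2a\lambda(\beta(u,w))\qquad(u\in H^r,\ a\in H),
\]
and Lemma \ref{lem:ord}(iii) forces $\lambda(\beta(u,w))=0$. So the zeros of $\lambda\circ q$ form the
radical of $\lambda\circ\beta$, which is a proper subspace. Dividing it out, we get
$\lambda\circ q=q'\circ\pi$ with $\pi\colon H^r\to H^{r'}$ surjective, $r'\ge1$, and $q'(u)>0$ for
$u\ne0$. Thus every null family of $q'$ over $H$ is zero. Multiplying $\lambda$ and $q'$ by a power of
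$t^2$, we may assume that $q'$ has coefficients in $\cO$.

Choose $j$ by Theorem \ref{thm:gr} for the equation $\sum_iq'(u_i)=0$ in $r'2^n$ vectors. Let $(u_i)$ be
a finite family in $\cO^{r'}$, of any length, with $\sum_iq'(u_i)\equiv0$ modulo $t^j$. As the residue
field is real, the least valuation of an entry of the $u_i$ is half the valuation of the trace of
$\sum_iu_iu_i^*$. It is therefore unchanged when we pass to $r'2^n$ vectors by Lemma \ref{lem:short}.
By the choice of $j$, all $u_i$ are divisible by $t$.

Let $L\subseteq H$ be a finite extension of $K$ over which $\lambda$, $\pi$ and $q'$ are defined. The
ring $\cO\cap L$ is a localization of the integral closure of $\cO\cap K$ in $L$. So it equals $B_\p$
for a finitely generated $\kk$-algebra $B$, which we may take to contain $t$ and the coefficients of
$q'$. We have just shown \eqref{eq:obs} for $B_\p$. By Lemma \ref{lem:basic}(c), it holds for $B$ after
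inverting one element outside $\p$.
\end{proof}

\subsection{The algorithm}\label{subs:alg}

\begin{theorem}\label{thm:alg}
There is an algorithm which, given a finitely generated $\kk$-algebra $A$ and a quadratic map
$q\colon A^r\to A^l$, computes generators of $Z(q)$.
\end{theorem}

\begin{proof}
We describe, uniformly in $n$, a procedure $F_n$ computing $Z(q)$ over function fields of transcendence
degree at most $n$, and a procedure $R_n$ computing it over finitely generated $\kk$-algebras of
dimension at most $n$.

\smallskip
{\bf The procedure $F_0$.} Over $\kk(\sqrt{-1})$ every quadratic map is full. Over $\kk$, every element
of $C(q)$ is a sum of $r$ values by Lemma \ref{lem:short}. So a basis of $Z(q)$ is found by quantifier
elimination.

\smallskip
{\bf From $F_n$ to $R_n$.} Given $W$ and $\p$, we compute $Z(q_{W,\p})$ with $F_n$. After clearing
denominators in the linear equations of this subspace, $\red_\p(W)$ is the kernel of an explicit map
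from $W$ to a power of $A/\p$. So it can be computed. Now enumerate all pairs consisting of a null family
and a finite sequence of primes. The family generates a submodule of $Z(q)$. By \eqref{eq:sound},
reducing $A^r$ along the sequence gives a module containing $Z(q)$. Stop when the two agree. This happens
by Lemma \ref{lem:basic}(a) and Theorem \ref{thm:red}.

\smallskip
{\bf From $R_{n-1}$ to $F_n$.} In transcendence degree $0$ use $F_0$. Otherwise search simultaneously for
a spanning null family and for an obstruction. The data in Definition \ref{def:obs} can be enumerated, and
\eqref{eq:obs} can be tested with $R_{n-1}$ because $\dim B/t^jB\le n-1$. By Proposition \ref{prop:obs},
one of the searches succeeds. In the first case $Z(q)=K^r$. In the second case restrict $q$ to the proper
subspace $K^r\cap\ker\pi$, which does not change $Z(q)$, and start again. There are at most $r$ such
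restrictions.
\end{proof}

\section{Membership and finite convergence}\label{sec:mem}

We return to polynomials. Subsections \ref{subs:pos} and \ref{subs:fc} derive the decidability results
from Theorem \ref{thm:alg}. Subsections \ref{subs:dio} and \ref{subs:undec} show that they extend neither
to archimedean quadratic modules nor to preorderings of noncompact sets.

\subsection{An exact Positivstellensatz}\label{subs:pos}

The positive results hold for all $M=M(g)$ satisfying
\begin{equation}\label{eq:ball}
(N-\|x\|^2)\,M\subseteq M\qquad\text{for some }N\in\N.
\end{equation}
By Theorem \ref{thm:ps}, this includes $T(g)$ whenever $S(g)$ is compact. It also includes
$M(b,g_1,\dots,g_s,bg_1,\dots,bg_s)$ for $b=N-\|x\|^2$.

Given $f,g_1,\dots,g_s\in\kk[x]$, consider the quadratic form
\begin{equation}\label{eq:form}
q(a,a_0,\dots,a_s):=-fa^2+\sum_{i=0}^sg_ia_i^2
\end{equation}
over $\kk[x]$. Let the ideals $J,J_0,\dots,J_s$ be the images of $Z(q)$ under the coordinate projections.

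\begin{theorem}[Exact Positivstellensatz]\label{thm:pos}
Suppose that $M=M(g)$ satisfies \eqref{eq:ball}. Then
\[
f\in M\quad\iff\quad 1\in J\ \text{ and }\ f\in g_0J_0^2+\dots+g_sJ_s^2.
\]
\end{theorem}

\begin{proof}
A representation $f=\sum_{i,j}g_ia_{ij}^2$ over $\kk$ is a null family of $q$. It shows that $1\in J$ and
$a_{ij}\in J_i$. So the conditions are necessary.

For the converse we use a partition of unity, in the spirit of \cite{sc,bss}. A null family generating
$Z(q)$ gives an identity
\[
\tau f=\sum_ig_i\sum_{j=1}^ma_{ij}^2,
\]
where $a_{i1},\dots,a_{im}$ generate $J_i$ and $\tau$ is the sum of the squares of generators of $J$. Since
$1\in J$, we have $\tau>0$ on $\R^n$. Let $a_i$ be the column $(a_{ij})_j$. By the second condition,
$f=\sum_ig_i\,a_i^*G_ia_i$ for symmetric matrices $G_i$ over $\kk[x]$. Hence, for every $h\in\R[x]$,
\[
f=h\tau f+(1-h\tau)f=\sum_ig_i\,a_i^*\big(hI+(1-h\tau)G_i\big)a_i.
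\]
Let $D$ be the ball $\|x\|^2\le N$, and fix $\ep>0$ with $m\ep<1/\tau$ on $D$. Choose $h$ so close to
$1/\tau$ on $D$ that $h>m\ep$ there, and that all entries of the matrices $(1-h\tau)G_i$ have absolute value
less than $\ep$ there. If $E$ is one of these matrices and $u\in\R[x]^m$, then
\[
u^*(hI+E)u=(h-m\ep)\sum_ju_j^2
+\frac14\sum_{j,k}\Big((\ep+E_{jk})(u_j+u_k)^2+(\ep-E_{jk})(u_j-u_k)^2\Big).
\]
By Theorem \ref{thm:ps}, this lies in $M(N-\|x\|^2)$. Now \eqref{eq:ball} gives $f\in M$.
\end{proof}

\begin{corollary}\label{cor:dec}
There is an algorithm which decides whether $f\in M(g)$, given $f$ and a tuple $g$ for which $M(g)$ satisfies
\eqref{eq:ball}. In particular, membership in $T(g)$ is decidable, uniformly in $g$, when $S(g)$ is compact.
\end{corollary}

\begin{proof}
Compute $J,J_0,\dots,J_s$ by Theorem \ref{thm:alg} and test the two ideal memberships of Theorem
\ref{thm:pos}.
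\end{proof}

\subsection{Finite convergence}\label{subs:fc}

The link between finite convergence and membership is known, cf.\ \cite[Section 4.1]{ma} and
\cite[Corollary 4.2.4]{ks}. We recall the argument.

\begin{lemma}\label{lem:fc}
Let $M=M(g)$ with $S(g)$ compact and nonempty. The hierarchy of $M$ has finite convergence for $f$ if and only
if $f-f_*\in M+\sqrt{\supp M}$.
\end{lemma}

\begin{proof}
Put $I:=\sqrt{\supp M}$. Suppose that $f-f_*\in M+p$ with $p^e\in\supp M$. For $\ep>0$,
\[
\ep+p=\ep\Big(\sum_{i<e}\binom{1/2}{i}(p/\ep)^i\Big)^2+h_\ep p^e
\]
with $\deg h_\ep$ bounded independently of $\ep$. Writing $h_\ep$ as a difference of two squares, we get
$f-f_*+\ep\in M^{(d)}$ with $d$ independent of $\ep$.

For the converse it suffices to show that the image of $M^{(d)}$ in $\R[x]/I$ is closed in its
finite-dimensional span. Let $P_d$ be the space of polynomials of degree at most $d$, and put
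$L_i:=\{a\in P_d\mid g_ia\in I\}$. The set in question is the image of the homogeneous quadratic map
\[
\prod_i(P_d/L_i)^{\dim P_d}\to\R[x]/I,\qquad(a_{ij})\mapsto\sum_{i,j}g_ia_{ij}^2.
\]
By \cite[Lemma 4.1.3]{ks} we have $(I-M)\cap M\subseteq I$. So if the sum lies in $I$, then each $g_ia_{ij}^2$
does, and $a_{ij}\in L_i$ because $I$ is radical. The map thus vanishes only at the origin. It is therefore
proper and has closed image.
\end{proof}

\begin{corollary}\label{cor:decfc}
Finite convergence is decidable, uniformly in $f$ and $g$, when $S(g)\ne\varnothing$ and $M(g)$ satisfies
\eqref{eq:ball}. In particular, finite convergence of the Schm\"udgen hierarchy on compact sets is decidable.
\end{corollary}

\begin{proof}
The minimum $f_*\in\kk$ is computable. Each $M^{(d)}\cap-M^{(d)}$ is a vector space which is semialgebraic over
$\kk$, so $\supp M$ is generated by its elements over $\kk$. By Lemma \ref{lem:basic}(b) and Theorem
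\ref{thm:alg}, applied to the form $\sum_ig_ia_i^2$, we can compute generators of $\supp M$. From these we get
generators $p_1,\dots,p_e$ of its radical. The module
\[
M+\sqrt{\supp M}=M(g,\pm p_1,\dots,\pm p_e)
\]
again satisfies \eqref{eq:ball}. Apply Lemma \ref{lem:fc} and Corollary \ref{cor:dec}.
\end{proof}

\subsection{Linear systems in sums of squares}\label{subs:dio}

We turn to the negative results. Two known devices enter the next proof. Euler operators translate Diophantine
equations into linear differential equations, as in \cite{dl}. Taylor's formula translates derivatives into
linear equations whose unknowns lie in prescribed subrings, as in Becker's example \cite{be}. What we add is that
sums of squares can confine an unknown to a subring, and can make its coefficients nonnegative.

\begin{proposition}\label{prop:dio}
Let $E\subseteq\Q_{>0}^m$ be recursively enumerable. Then there are $n,l\in\N$ and $v_1,\dots,v_N\in\Q[x]^l$ such
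that for all $c\in\R^m$, with $\gamma(c):=(c_1,\dots,c_m,1,\dots,1)\in\R^l$,
\[
c\in\conv E\quad\iff\quad\gamma(c)=\sum_{j=1}^N\sigma_jv_j\ \text{ for some }\sigma_j\in\Sigma\R[x]^2.
\]
\end{proposition}

\begin{proof}
Let $D\subseteq\N^{m+2}$ be the set of all points
\[
2\,(a_0,\dots,a_m,\,a_0^2+\dots+a_m^2)\quad\text{with}\quad a\in\N^{m+1},\quad(a_1/a_0,\dots,a_m/a_0)\in E.
\]
It is recursively enumerable. By the Davis--Putnam--Robinson--Matiyasevich theorem \cite{mat}, there is an integer
polynomial $P$ whose zero set in $\N_0^{h+1}$ projects onto $D$ under the first $m+2$ coordinates. Take variables
$z=(z_0,\dots,z_h)$ and write
\[
\mathcal P:=P(z_0\partial_0,\dots,z_h\partial_h)=\sum_{|\alpha|\le d}p_\alpha\partial^\alpha
\qquad(p_\alpha\in\Z[z],\ d\ge1).
\]
For $u\in\R[z]$ put $\bar u:=u(z_0,\dots,z_{m+1},1,\dots,1)$. Since $\mathcal Pz^e=P(e)z^e$, the polynomials
$\bar u$ with $\mathcal Pu=0$ are exactly the linear combinations of the monomials with exponents in $D$.

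The set $D$ lies on a strictly convex paraboloid. So every exponent occurring in such a combination is a vertex of
its Newton polytope. If the combination is a sum of squares, all its coefficients are therefore nonnegative. The
converse holds because the exponents are even. With $c_0:=1$, it follows that $c\in\conv E$ if and only if some
$u\in\R[z]$ satisfies
\begin{equation}\label{eq:pde}
\mathcal Pu=0,\qquad\bar u\text{ is a sum of squares},\qquad(\partial_iu)(1,\dots,1)=c_i\quad(0\le i\le m).
\end{equation}

Now let $x:=(z,w,t)$, where $w=(w_0,\dots,w_h)$ and $t$ are new variables. Let $\delta_i$ be the multi-index with
$\partial^{\delta_i}=\partial_i$. Consider the following conditions on unknowns $W$ and $U_\alpha$ ($|\alpha|\le d$)
in $\R[x]$, where all ideals and quadratic modules are formed in $\R[x]$:
\begin{align}
&1\pm U_\alpha\in M(1-4t^2-4\|z\|^2),\qquad1\pm W\in M(1-4t^2-4\|w\|^2),\label{eq:c1}\\
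&W-\sum_\alpha U_\alpha\frac{(w-z)^\alpha}{\alpha!}\in(t-1)+(w_0-z_0,\dots,w_h-z_h)^{d+1},\label{eq:c2}\\
&\sum_\alpha p_\alpha U_\alpha\in(t-1),\label{eq:c3}\\
&U_0\in\Sigma\R[x]^2+(t-1,\,z_{m+2}-1,\dots,z_h-1),\label{eq:c4}\\
&U_{\delta_i}-c_i\in(t-1,\,z_0-1,\dots,z_h-1)\qquad(0\le i\le m).\label{eq:c5}
\end{align}

Suppose that they hold. By \eqref{eq:c1}, for each $(z,t)$ in a ball, $U_\alpha$ is a bounded polynomial function of
$w$. So $U_\alpha$ does not involve $w$. Likewise $W$ does not involve $z$. Define $u$ by $u(w)=W|_{t=1}$. By
\eqref{eq:c2} and the uniqueness of Taylor expansions, $U_\alpha|_{t=1}=(\partial^\alpha u)(z)$. Then
\eqref{eq:c3}--\eqref{eq:c5} give \eqref{eq:pde}.

Conversely, let $u$ satisfy \eqref{eq:pde}. Put $W:=t^ku(w)$ and $U_\alpha:=t^k(\partial^\alpha u)(z)$. Then
\eqref{eq:c2}--\eqref{eq:c5} hold for every $k$. On the two balls we have $|t|\le\frac12$. So \eqref{eq:c1} holds for
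large $k$, by Theorem \ref{thm:ps} applied in $\R[z,t]$ and in $\R[w,t]$.

Finally, write each membership in \eqref{eq:c1}--\eqref{eq:c5} as an equation with unknown multipliers, and write each
unrestricted unknown as a difference of two sums of squares. This gives a linear system with coefficients in $\Q[x]$
whose unknowns are sums of squares. Its right-hand sides are $c_1,\dots,c_m$, each occurring once, and otherwise $0$
or $1$. Add an equation with right-hand side $1$ to each equation with right-hand side $0$. After reordering the
equations, the system has the required form.
\end{proof}

\subsection{Undecidability}\label{subs:undec}

We now make the system of Proposition \ref{prop:dio} appear after one step of facial reduction. The multipliers
$\sigma_j$ must be sums of squares on all of $\R^n$, however small the feasible set is. This is why a ball constraint
does not help.

\begin{theorem}[Universality of Putinar certificates]\label{thm:univ}
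Let $E\subseteq\Q_{>0}^m$ be recursively enumerable. There are a tuple $g$ of polynomials over $\Q$ and linear forms
$\ell_0,\dots,\ell_m$ over $\Z$ with the following properties. The set $S(g)$ is a box with nonempty interior, and
$M(g)$ is archimedean. For every $c\in\R_{>0}^m$, the linear form $\ell_c:=\ell_0+\sum_ic_i\ell_i$ has minimum $0$ on
$S(g)$, and the following are equivalent:
\begin{enumerate}[\rm(i)]
\item $c\in\conv E$;
\item $\ell_c\in M(g)$;
\item Lasserre's hierarchy has finite convergence for $\ell_c$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $v_1,\dots,v_N$ from Proposition \ref{prop:dio}, and new variables $x_0$ and $y=(y_1,\dots,y_l)$. Put
$b_\nu:=1-4x_\nu^2$ for $0\le\nu\le n$, and $Q:=[-\frac12,\frac12]^{n+1}$. Choose $\rho\in\N$ so large that all entries
of the vectors
\[
v_j':=v_j+\rho\,(1-x_0)\,(1,\dots,1)
\]
are positive on $Q$. Let $g$ consist of the polynomials
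\begin{align}
&b_\nu,\qquad1-y_i^2,\label{eq:g1}\\
&(1-x_0)y_i,\qquad(1-x_0)b_\nu y_i,\qquad\langle v_j',y\rangle\label{eq:g2}
\end{align}
for all $\nu,i,j$. Then $S(g)=Q\times[0,1]^l$, and the generators \eqref{eq:g1} make $M(g)$ archimedean. Put
$\ell_c:=\langle\gamma(c),y\rangle$. As $\gamma(c)$ has positive entries, the minimum of $\ell_c$ on $S(g)$ is $0$. Since
$S(g)$ has nonempty interior, $\supp M(g)=0$. So (ii) and (iii) are equivalent by Lemma \ref{lem:fc}.

Suppose that (i) holds, and write $\gamma(c)=\sum_j\sigma_jv_j$. For every $k$, the vector
$\gamma(c)-x_0^{2k}\sum_j\sigma_jv_j'$ vanishes at $x_0=1$. So it equals $(1-x_0)(h_1,\dots,h_l)$ with
$h_i\in\R[x_0,x]$. For large $k$ all $h_i$ are positive on $Q$, and then $h_i\in M(b_0,\dots,b_n)$ by Theorem
\ref{thm:ps}. Therefore
\[
\ell_c=\sum_jx_0^{2k}\sigma_j\langle v_j',y\rangle+\sum_ih_i\,(1-x_0)y_i\in M(g).
\]

Suppose that (ii) holds, and set $y=0$ in a representation of $\ell_c$. Both $\ell_c$ and the generators \eqref{eq:g2}
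become zero. The generator $g_0=1$ and the generators \eqref{eq:g1} are positive on the interior of $Q$, so their
multipliers vanish identically for $y=0$. Being sums of squares, these multipliers lie in $(y_1,\dots,y_l)^2$. Now compare
the terms linear in $y$ and set $x_0=1$. Only the generators $\langle v_j',y\rangle$ contribute, and we obtain
$\gamma(c)=\sum_j\sigma_jv_j$ with $\sigma_j\in\Sigma\R[x]^2$. By Proposition \ref{prop:dio}, this gives (i).
\end{proof}

\begin{corollary}\label{cor:undec}
There is a fixed tuple $g$ over $\Q$, with $S(g)$ a box and $M(g)$ archimedean, for which the following hold.
\begin{enumerate}[\rm(a)]
\item It is undecidable whether a linear form with integer coefficients lies in $M(g)$.
\item It is undecidable whether Lasserre's hierarchy has finite convergence for such a form. When it does, no computable
function of the form bounds the order at which the minimum is reached.
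\item The linear forms in $M(g)$ do not form a semialgebraic set.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $H\subseteq\N$ be recursively enumerable and undecidable. Apply Theorem \ref{thm:univ} to $E:=\{(i,i^2)\mid i\in H\}$.
For $i\in\N$ we have $(i,i^2)\in\conv E$ if and only if $i\in H$. This gives (a) and the first part of (b). Exactness at a
given order is decidable by quantifier elimination, so the second part follows. For (c), note that the extreme points of
$\conv E$ form a countably infinite set.
\end{proof}

\begin{corollary}\label{cor:undecT}
There is a preordering with finitely many generators over $\Q$ in which membership of integer linear forms is undecidable.
There is also an ideal, generated over $\Q$, such that it is undecidable whether an integer linear form is a sum of squares
modulo this ideal.
\end{corollary}

\begin{proof}
With $E$ as in the last proof, let $g_j:=\langle v_j,y\rangle$. Products of two or more $g_j$ lie in $(y_1,\dots,y_l)^2$. So
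does the multiplier of $g_0=1$ in any representation of $\ell_c$, as we see by setting $y=0$. Comparing the terms linear in
$y$, we find that $\ell_c\in T(g)$ implies $c\in\conv E$. The converse is immediate from Proposition \ref{prop:dio}.

For the second claim take new variables $r_1,\dots,r_N$. A polynomial in $\R[x,y]$ lies in $T(g)$ if and only if it is a sum
of squares modulo $(r_1^2-g_1,\dots,r_N^2-g_N)$. This follows by expanding in the basis of squarefree monomials in the $r_j$
and taking the coefficient of $1$.
\end{proof}

\subsection{Examples}

Three small examples show the reduction at work and explain the shape of the results.

\begin{example}
Let $n=1$, $f=x$ and $g_1=x^3$, so that \eqref{eq:form} reads $q=-xa^2+a_0^2+x^3a_1^2$ over $A=\kk[x]$. Three reductions at
the prime $(x)$ give
\[
A^3\ \supsetneq\ A\oplus(x)\oplus A\ \supsetneq\ (x)\oplus(x)\oplus A\ \supsetneq\ (x)\oplus(x^2)\oplus A.
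\]
In the obvious basis of the last module, $q$ becomes $x^3(-a^2+xa_0^2+a_1^2)$. This form is full, since every polynomial is a
difference of two squares. So the last module is $Z(q)$, and $J=(x)$. We recover the fact that $x\notin M(x^3)$.
\end{example}

\begin{example}
Consider the classical form $a_1^2+x_1a_2^2+x_2a_3^2-x_1x_2a_4^2$ over $\kk(x_1,x_2)$. It is indefinite for every ordering,
and hence full over every real closure. Its two residue forms along $x_2=0$ are $a_1^2+x_1a_2^2$ and $a_3^2-x_1a_4^2$. Each of
them is definite for some ordering of $\kk(x_1)$, so all null families of the original form are zero. Thus the valuations in
Theorem \ref{thm:lgp} cannot be replaced by orderings.
\end{example}

\begin{example}
The polynomials
\[
g_1=1-x^2-y^2,\qquad g_2=(1+x^2)y,\qquad g_3=(2+x^2)y
\]
describe a half disk, and $M(g)$ is archimedean. Let $f=y$. The identities $(1+x^2)f=g_2$ and $(2+x^2)f=g_3$ show that
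$J=J_2=J_3=(1)$. Since $f=g_3-g_2$, both conditions of Theorem \ref{thm:pos} hold. They continue to hold when the products of
the $g_i$ are added as generators, so $y\in T(g)$.

If $y$ were in $M(g)$, the argument used for Theorem \ref{thm:univ} would give
\[
1=\sigma_2\,(1+x^2)+\sigma_3\,(2+x^2)\qquad\text{with}\quad\sigma_2,\sigma_3\in\Sigma\R[x]^2.
\]
This is impossible for reasons of degree. So \eqref{eq:ball} cannot be weakened to archimedeanity in Theorem \ref{thm:pos}.
For this problem the Schm\"udgen hierarchy has finite convergence, and Lasserre's hierarchy does not.
\end{example}

\end{document}
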